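\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\EG}{\underline{E\Gamma}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\Lo}{\mathscr{L}}

\title{Cyclic homology with linear propagation and the Chern--Baum--Connes assembly map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every countable discrete group $\Gamma$ we prove that the complexified Chern--Baum--Connes assembly map is an isomorphism from $K^*_{top}(\Gamma)\otimes\C$ onto the classes of \emph{linear propagation} in $HP_*(\C\Gamma)$. These are the classes of cycles whose component of degree $k$ has total word length $O(k)$.

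The result holds with coefficients: for every $\Gamma$-algebra $A$, assembly from the classifying space for proper actions is an isomorphism onto the periodic cyclic homology with linear propagation of $A\rtimes\Gamma$. In this generality no superlinear bound can replace the linear one.

It follows that the Chern character of every class in $K_n(A\rtimes\Gamma)$, $n\geq0$, is in the image of the assembly map. This proves the Bass conjecture with Schatten class coefficients for all groups. It also extends the delocalised index formula from geometric cycles to arbitrary $K$-theory classes.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a countable discrete group. Following the program of Baum and Connes \cite{BC}, Carrillo Rouse, Wang and Wang constructed in \cite{CWW} the Chern--Baum--Connes assembly map
\begin{equation}\label{eqCBC}
ch_\mu^\Gamma: K^*_{top}(\Gamma)\longrightarrow H_*(\Gamma,F\Gamma)\stackrel{B}{\longrightarrow}HP_*(\C\Gamma).
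\end{equation}
Here $H_*(\Gamma,F\Gamma)=\bigoplus_{\langle g\rangle}\bigoplus_k H_{*+2k}(\Gamma_g;\C)$, where $\langle g\rangle$ runs over the conjugacy classes of elements of finite order and $\Gamma_g$ is the centralizer. The map $B$ is Burghelea's injection \cite{Bur}. The main theorem of \cite{CWW} says that (\ref{eqCBC}) is well defined, and computes its pairing with cyclic cocycles by a fixed point formula. A formula of this kind for the analytic index of Dirac operators is proved in \cite{PPST}. Two problems remain.
\begin{enumerate}
\item Decide in which sense (\ref{eqCBC}) is an isomorphism. Its injectivity is raised as a question in \cite{CWW}, and it is known for related assembly maps \cite{Yu,CT}. It cannot be onto $HP_*(\C\Gamma)$ in general, because elements of infinite order may contribute to this group \cite{Bur,EM}.
\item Decide whether the fixed point formula accounts for the cyclic pairings of \emph{all} $K$-theory classes of the group algebra, or of its stabilisation $\mathcal S[\Gamma]$ by the Schatten ideals. This would follow from surjectivity of the $K$-theoretic assembly map for $\mathcal S[\Gamma]$, which is not known.
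\end{enumerate}
We solve both problems for every group, using the following growth condition. Throughout, $A$ is a unital complex algebra with an action of $\Gamma$, and $A\rtimes\Gamma$ is the algebraic crossed product.

\begin{definition}\label{deflin}
A periodic chain $(c_k)$ of $A\rtimes\Gamma$ has \emph{linear propagation} if there are a finitely generated subgroup of $\Gamma$, with word length $|\cdot|$, and a constant $K$ such that each $c_k$ is a sum of tensors $a_0g_0\otimes\dots\otimes a_kg_k$ with all $g_i$ in that subgroup and
\[
|g_0|+\dots+|g_k|\leq K(k+1).
\]
These chains form a complex $CP^{\lin}(A\rtimes\Gamma)$, with homology $HP^{\lin}_*(A\rtimes\Gamma)$.
\end{definition}

The Chern character of an idempotent is the basic example. Our main technical result concerns Connes' periodicity operator $S$. A tuple $(g_0,\dots,g_k)$ describes a periodic path in $\Gamma$. Let $C(Z(n))$ be the cyclic module spanned by the tensors whose path has length at most $n$ per period, and $C(Z[R])$ the one spanned by those whose whole path has diameter at most $R$ (see Section \ref{secprelim}).

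\begin{theorem}[Nilpotence of the periodicity operator]\label{thmnil}
Let $D\geq2$ and $\varepsilon>0$. There are $R_0$ and $n_0$, depending only on $D$ and $\varepsilon$, with the following property. If $\Gamma$ has a symmetric generating set with at most $D$ elements, $R\geq R_0$, $n\geq n_0$ and $m\geq\varepsilon n$, then for every $A$
\[
S^m=0\quad\text{on}\quad HC_*\big(C(Z(n))/C(Z(n)\cap Z[R])\big).
\]
\end{theorem}

The use of nilpotence of $S$ in this subject goes back to Eckmann \cite{Eck}, under hypotheses on homological dimension; see also \cite{JOR,EM}. The closest earlier results without hypotheses on $\Gamma$ are the two OpenAI preprints \cite{OA1,OA2}. They prove that the Hattori--Stallings trace on $K_0(\C\Gamma)$, and on $K_0(\ell^1\Gamma)$, is supported on finitely many classes of elements of finite order. The first rests on a vanishing theorem for top-dimensional scalar cycles whose simplices are connected subsets of a graph. Theorem \ref{thmnil} treats all conjugacy classes at once, including the trivial one, with arbitrary coefficients and with an exponent that is an arbitrarily small fraction of $n$.

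We do not use the theorems of \cite{OA1,OA2}, but several of our ideas appear there first. In \cite{OA1}, high degree is played against the merely exponential number of paths, and one averages over a measure preserving action, following \cite{BS}. In \cite{OA2}, step functions are averaged over time windows and summarised by exponential weights. Such weights also underlie Gromov's smoothing \cite{Gr}. We combine them with Maurey's random rounding \cite{Pi}, with a bound on dimension by covering numbers in the spirit of \cite{LW}, and with the local lemma \cite{MT}.

Theorem \ref{thmnil} gives the following statement, where $H^\Gamma_*(-;HP(A))$ is the equivariant homology theory of Davis and L\"uck \cite{DL}.

\begin{theorem}[The isomorphism theorem]\label{thmiso}
For every $\Gamma$ and every $A$, the assembly map to $HP_*(A\rtimes\Gamma)$ factors through an isomorphism
\begin{equation}
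H_*^\Gamma(\EG;HP(A))\stackrel{\cong}{\longrightarrow}HP^{\lin}_*(A\rtimes\Gamma).
\end{equation}
Surjectivity fails, for suitable $\Gamma$ and $A$, if the bound $K(k+1)$ is replaced by any function $f(k)$ with $f(k)/k\to\infty$.
\end{theorem}

Isomorphisms of this type were obtained by Puschnigg for hyperbolic groups, in local cyclic homology of Banach group algebras \cite{Pu}. The Baum--Connes conjecture itself is false with coefficients \cite{HLS}, and a counterexample without coefficients has been announced \cite{OA3}. For $A=\C$ we obtain the answer to the first problem.

\begin{theorem}[The Chern--Baum--Connes isomorphism]\label{thmCBC}
For every $\Gamma$, the map $HP_*^{\lin}(\C\Gamma)\to HP_*(\C\Gamma)$ is injective, and (\ref{eqCBC}) induces an isomorphism
\begin{equation}
ch_\mu^\Gamma:K^*_{top}(\Gamma)\otimes\C\stackrel{\cong}{\longrightarrow}HP^{\lin}_*(\C\Gamma).
\end{equation}
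\end{theorem}

For the second problem, let $\mathcal S=\bigcup_p\mathcal L^p$ be the union of the Schatten ideals. Let $ch^{\mathcal S}:K_n(\mathcal S[\Gamma])\to HP_n(\C\Gamma)$ be the Chern character followed by the operator trace \cite{CT,EM}.

\begin{theorem}[Every Chern character is geometric]\label{thmK}
Let $n\geq0$.
\begin{enumerate}
\item The Chern character of every class in $K_n(A\rtimes\Gamma)$ is in the image of the assembly map $H_n^\Gamma(\EG;HP(A))\to HP_n(A\rtimes\Gamma)$.
\item The image of $ch^{\mathcal S}$ spans exactly $B(H_n(\Gamma,F\Gamma))$. For every $\xi\in K_n(\mathcal S[\Gamma])$ there is a unique class $\sum_i\lambda_i[M_i,x_i]\in K^n_{top}(\Gamma)\otimes\C$ which $ch_\mu^\Gamma$ maps to $ch^{\mathcal S}(\xi)$. For a periodic cyclic class $\tau_g$ supported on the conjugacy class of $g$, one has, in the notation of \cite{CWW},
\begin{equation}\label{eqindex}
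\langle\xi,\tau_g\rangle=
\begin{cases}
\sum_i\lambda_i\,\langle ch^g_{M_i}(x_i)\wedge Td_g^{M_i},\pi_g^*\tau_g\rangle&\text{if $g$ has finite order,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
\end{enumerate}
\end{theorem}

The second statement contains the \emph{Bass conjecture for $\mathcal S\Gamma$} of Engel and Marcinkowski \cite[Definition 3.5]{EM}. The first one, for $n=0$ and $A=\C$, recovers the trace theorem of \cite{OA1}. Our results are algebraic, and they do not contain the $\ell^1$ theorem of \cite{OA2}.

\section{Preliminaries}\label{secprelim}

We write $\T=\R/\Z$ and $\e(t)=\exp(2\pi it)$. For a cyclic vector space $M$, the periodic complex $CP(M)$ is the $\Z/2$-graded product of the $M_k$, with differential $\partial=b+B$. The group $HC_k(M)$ is computed by the truncation $M_k\oplus M_{k-2}\oplus\cdots$, and $S$ forgets the top component \cite{Lo}.

\subsection{Cyclic chains and loops}

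Let $Z$ be the cyclic set with $Z_k=\Gamma^{k+1}$. For $\sigma=(g_0,\dots,g_k)$ put $C_\sigma=Ag_0\otimes\dots\otimes Ag_k$. The cyclic module of $A\rtimes\Gamma$ is $C(Z)=\bigoplus_\sigma C_\sigma$, and an operator which takes $\sigma$ to $\sigma'$ maps $C_\sigma$ to $C_{\sigma'}$. Each cyclic subset $X\subset Z$ thus defines a cyclic submodule $C(X)$.

To $\sigma$ we attach its \emph{monodromy} $g=g_0\cdots g_k$ and the sequence
\[
x_i=g_0\cdots g_i\quad(0\leq i\leq k),\qquad x_{i+k+1}=gx_i\quad(i\in\Z).
\]
Put $V(\sigma)=\{x_i:i\in\Z\}$. Up to a left translation, which conjugates $g$, the cyclic operators delete, repeat or shift the terms of this sequence. Hence, for a finite symmetric set $F\ni1$,
\[
Z[F]=\{\sigma:V(\sigma)^{-1}V(\sigma)\subset F\}
\]
is a cyclic subset. The entries of its simplices lie in $F$, and their monodromies have finite order.

Suppose now that $\Gamma$ is finitely generated, with left invariant word metric $d$ and balls $B_R$ about $1$. We put $Z[R]=Z[B_R]$, and we use two more cyclic subsets:
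\begin{itemize}
\item $Z(n)$, defined by $|g_0|+\dots+|g_k|\leq n$;
\item $Y[R]$, defined by the condition that the image of $V(\sigma)$ in the Schreier graph $T_g=g^{\Z}\backslash\Gamma$ has diameter at most $R$.
\end{itemize}

The realisation $|\Lambda^k|\cong\T\times\Delta^k$ of the standard cyclic simplex is the space of nondecreasing right continuous maps $\lambda:\R\to\Z$ with $\lambda(t+1)=\lambda(t)+k+1$, modulo addition of multiples of $k+1$; compare \cite{Dr}. A point of $|Z|$ therefore determines a step function $x(t)=x_{\lambda(t)}$ with $x(t+1)=gx(t)$, up to left translation. We call it a \emph{loop}. The circle acts by translating time. The \emph{length} of a loop is the sum of the sizes of its jumps over one period. Membership in $|Z(n)|$, $|Y[R]|$ or $|Z[R]|$ is given by the corresponding condition on the loop.

\subsection{Equivariant cohomology and the periodicity operator}

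We use sheaf cohomology with complex coefficients. For a $\T$-space $U$, let $u\in H^2_\T(U)$ be the pullback of the generator of $H^2(B\T)$ to the Borel construction $U_{h\T}$. The first vanishing power of $u$ is, up to convention, the index of Fadell and Rabinowitz \cite{FR}.

\begin{lemma}\label{lemS}
Let $X'\subset X$ be cyclic subsets of $Z$. If $u^m=0$ on $U=|X|\setminus|X'|$, then $S^m=0$ on $HC_*(C(X)/C(X'))$.
\end{lemma}

\begin{proof}
Put $M=C(X)/C(X')$, so that $M_\sigma=0$ for $\sigma\in X'$. By Connes' theorem, $HC_*(M)=H_*(\Lambda^{op};M)$, and $S$ is, up to sign, the cap product with $u\in H^2(B\Lambda)=H^2(B\T)$; see \cite{Co} and \cite[Chapters 6, 7]{Lo}.

Let $\mathscr K$ be the category of simplices of $X$ and cyclic operators. The standard complex for $H_*(\Lambda^{op};M)$ is $\bigoplus M_{\sigma_0}$, the sum being over the chains $\sigma_0\to\dots\to\sigma_p$ in $\mathscr K$. The cap product with a $q$-cochain $\varphi$ on $\mathscr K$ sends $(v;\sigma_0\to\dots\to\sigma_p)$ to
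\[
\varphi(\sigma_0\to\dots\to\sigma_q)\,(v';\sigma_q\to\dots\to\sigma_p),
\]
where $v'$ is the image of $v$ in $M_{\sigma_q}$. This vanishes unless $\sigma_q\notin X'$, and in that case none of $\sigma_0,\dots,\sigma_q$ is in $X'$. So the cap product depends only on the restriction of $\varphi$ to the full subcategory $\mathscr K'$ of simplices outside $X'$. Cochains on $\mathscr K'$ extend by zero, so it is enough to show that $u^m=0$ on $B\mathscr K'$.

For $\sigma\in\mathscr K'$ of degree $k$, let $U_\sigma\subset\T\times\Delta^k$ be the preimage of $U$. It is the product of $\T$ with the complement of a proper subcomplex of $\Delta^k$. This complement is star-shaped about the barycentre, so $(U_\sigma)_{h\T}$ is contractible. Hence
\[
B\mathscr K'\simeq\operatorname{hocolim}_\sigma\,(U_\sigma)_{h\T}.
\]
This space maps both to $U_{h\T}$ and to $\operatorname{hocolim}_\Lambda|\Lambda^k|_{h\T}\simeq B\Lambda$, compatibly with the maps to $B\T$. The class $u$ on $B\mathscr K'$ is thus pulled back from $U_{h\T}$.
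\end{proof}

A function $s$ on a $\T$-space has \emph{weight} $w\in\Z$ if $s(\tau\cdot x)=\e(w\tau)s(x)$.

\begin{lemma}\label{lemsections}
Let a countable group $N$ act freely on a $\T$-space $X$, commuting with $\T$, so that $X\to X/N$ is a covering of a paracompact Hausdorff space. Let $\Omega_0$ be a compact $N$-space with an invariant probability measure and trivial $\T$-action. Suppose that a family of continuous $N$-invariant functions of nonzero weights on $X\times\Omega_0$ has no common zero, and that at most $m$ of them are nonzero at any point. Then $u^m=0$ on $X/N$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the spectrum of $L^\infty(\Omega_0)$. It is compact and totally disconnected, has an invariant probability measure, and maps equivariantly to $\Omega_0$. Our functions define an invariant open cover of order at most $m$ of the paracompact space $W=(X\times\Omega)/N$. On each member a nonzero multiple of $u$ vanishes, and hence so does $u$. Working in $W/\T$, refine this cover by the union of $m$ families of pairwise disjoint open sets. Then $W$ is covered by $m$ invariant open sets on which $u=0$, so $u^m=0$ on $W$.

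The map $W_{h\T}\to(X/N)_{h\T}$ is a flat bundle with compact totally disconnected fibre $\Omega$. So $H^*_\T(W)$ is the cohomology of the base with coefficients in the local system of locally constant functions on $\Omega$. Integration over $\Omega$ retracts this system onto the constant one. Thus $H^*_\T(X/N)\to H^*_\T(W)$ is injective.
\end{proof}

\begin{lemma}\label{lemFourier}
Let $\phi$ be a Hilbert space valued $L^2$ function on $\T$ such that $\|\phi(\cdot+\tau)-\phi\|_{L^2}^2\leq v|\tau|$ for all $\tau$. Then $\sum_{|l|>L}\|\widehat\phi(l)\|^2\leq v/L$.
\end{lemma}

\begin{proof}
Apply Parseval's identity and average over $\tau\in[0,1/L]$. For $|l|>L$ the average of $|\e(l\tau)-1|^2$ is at least $2-1/\pi>1$.
\end{proof}

\section{Nilpotence of the periodicity operator}

\subsection{Loops of large diameter in a graph}

Let $T$ be a connected graph of degree at most $D$, on which a countable group $N$ acts by automorphisms, freely on the vertices. We identify $T$ with its vertex set. Consider step functions $x:\T\to T$, the distance between two of them being the measure of the set where they differ. Let $\Lo$ be the space of those which have length at most $n$ and whose image has diameter greater than $R$. Distinct $N$-translates of a loop are at distance $1$, so $\Lo\to\Lo/N$ is a covering of a metric space.

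\begin{proposition}\label{propmoving}
Given $D\geq2$ and $0<\varepsilon\leq1$, there are $R$ and $n_0$, independent of $T$ and $N$, such that $u^m=0$ on $\Lo/N$ whenever $n\geq n_0$ and $m\geq\varepsilon n$.
\end{proposition}

\begin{proof}
Put $\beta=\log(2D)>1$. A large constant $P$, depending only on $D$ and $\varepsilon$, will be fixed in Step 5. Choose an integer $\rho$ with $e^{64\beta P}2^{-\rho}\leq1/64$, and put
\[
R=4\rho,\qquad\delta=P/n,\qquad L=\lceil128/\delta\rceil,\qquad r=8\beta/\sqrt P,\qquad M=\lfloor\varepsilon n/4\rfloor.
\]
We take $P$, and then $n$, large enough that $r\leq1/50$, $\delta\leq1/8$, $M\geq\varepsilon n/5$ and $L\leq M/64$. We will map the loops to a Hilbert space, approximate the image within $r$ by exponentially many vectors, and apply random linear forms.

\medskip\noindent\textbf{Step 1: Changing time.}
Let $\Lo'$ be the space of loops of length at most $n$ which spend time at most $1/2$ in each set of diameter at most $R$. For $x\in\Lo$, let $w$ be the probability density on $\T$ proportional to $\int(d(x(t),x(s))-R)_+\,ds$. Let $W$ be its primitive on $\R$ for which $W(t)-t$ has mean zero. Define $x'$ by $x'(W(t))=x(t)$ wherever $w(t)>0$.

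The length of $x'$ is at most $n$. Its occupation measure is the marginal of a symmetric probability measure carried by pairs at distance greater than $R$, so $x'\in\Lo'$. The density $w$ depends continuously on $x$ in $L^1$, hence $x\mapsto x'$ is continuous. This map commutes with $N$ and $\T$. It is therefore enough to prove that $u^{4M}=0$ on $\Lo'/N$.

\medskip\noindent\textbf{Step 2: A map to Hilbert space.}
For $x\in\Lo'$, $\theta\in\T$ and $y\in T$ put
\[
E_\theta(y)=\frac1\delta\int_\theta^{\theta+\delta}d(y,x(t))\,dt,\qquad
p_\theta(y)=\frac{e^{-\beta E_\theta(y)}}{\sum_{y'}e^{-\beta E_\theta(y')}},
\]
\[
\psi(\theta)=\Big(\frac1\delta\int_\theta^{\theta+\delta}p_{\theta'}\,d\theta'\Big)^{1/2}\in\ell^2(T).
\]
The sum converges because spheres of radius $j$ have at most $D^j$ points. Each $\psi(\theta)$ is a unit vector. Define
\[
z(x)=(\widehat\psi(1),\dots,\widehat\psi(L))\in\mathscr H=\ell^2(T)^L.
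\]
Let $\tau\in\T$ act on the $l$-th summand of $\mathscr H$ by $\e(l\tau)$. Then $z$ is continuous and commutes with $N$ and $\T$. We claim that
\begin{equation}\label{eqenergy}
1/8\leq\|z(x)\|^2\leq1.
\end{equation}

Call $\theta$ \emph{good} if the length of $x$ on $(\theta,\theta+2\delta]$ is at most $32P$. The mean of this length is at most $2P$, so the good times have measure at least $15/16$. If $\theta$ is good and $\theta'\in[\theta,\theta+\delta]$, then $|E_{\theta'}(y)-d(y,x(\theta))|\leq32P$. Hence
\[
p_{\theta'}(y)\leq e^{64\beta P}(2D)^{-d(y,x(\theta))},
\]
and $\psi(\theta)$ has norm at most $1/8$ outside the ball of radius $\rho$ about $x(\theta)$.

Since $x\in\Lo'$, the pairs $(\theta,\theta')$ of good times with $d(x(\theta),x(\theta'))>2\rho$ have measure at least $3/8$. For such a pair $\langle\psi(\theta),\psi(\theta')\rangle\leq1/4$. As $\psi$ is real,
\[
\sum_{l\geq1}\|\widehat\psi(l)\|^2=\frac14\iint\|\psi(\theta)-\psi(\theta')\|^2\,d\theta\,d\theta'\geq\frac14\cdot\frac38\cdot\frac32=\frac9{64}.
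\]
On the other hand, $\|\psi(\theta+\tau)-\psi(\theta)\|^2\leq\|\psi(\theta+\tau)^2-\psi(\theta)^2\|_1\leq2|\tau|/\delta$. By Lemma \ref{lemFourier}, the frequencies above $L$ contribute at most $1/64$. This proves (\ref{eqenergy}).

\medskip\noindent\textbf{Step 3: An exponential net.}
We construct an $N$-set $\mathscr N$, and equivariant families of vectors $c_a\in\mathscr H$ and base points $o_a\in T$ indexed by $a\in\mathscr N$, with the following properties.
\begin{enumerate}
\item[(a)] Every $z(x)$ is within $r$ of some $c_a$.
\item[(b)] We have $1/4\leq\|c_a\|\leq1$, and $c_a$ is supported within $5\beta n$ of $o_a$.
\item[(c)] A ball of radius $30\beta n$ has at most $e^{Qn}$ points, and contains $o_a$ for at most $e^{Qn}$ indices $a$. Here $Q$ depends only on $D$.
\end{enumerate}

Split the jumps of $x$ into unit steps. This gives vertices $v_0,\dots,v_n$ with $d(v_{j-1},v_j)\leq1$, and times $0\leq t_1\leq\dots\leq t_n\leq1$, such that
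\begin{equation}\label{eqE}
E_\theta(y)=d(y,v_0)+\sum_{j=1}^n\big(d(y,v_j)-d(y,v_{j-1})\big)K_\theta(t_j).
\end{equation}
Here $K_\theta(s)$ is $1/\delta$ times the measure of the part of $[s,1]$ which projects to the arc $[\theta,\theta+\delta]$. The right hand side makes sense for arbitrary times in $[0,1]$, ordered or not, and it differs from $d(y,v_0)$ by at most $n$.

Round each $t_j$ independently to an endpoint $t_j^*$ of the interval of the grid $\frac1n\Z$ which contains it, so that $\E t_j^*=t_j$. Use (\ref{eqE}) with the times $t_j^*$ to define $E^*$, $p^*$, $\psi^*$ and $z^*$.

Fix $\theta$ and $y$. The variable $\Xi=\beta(E^*_\theta(y)-E_\theta(y))$ is a sum of independent terms. Each term takes values in an interval of length $\beta/P$ containing $0$. The $j$-th term vanishes unless the grid interval of $t_j$ meets the arc. It has mean zero unless this interval contains an end of the arc. Let $\nu(\theta)$ and $\nu'(\theta)$ count the indices $j$ of these two kinds. Then $\int\nu\leq P+1$ and $\int\nu'\leq2$, so
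\[
\omega(\theta)=\beta^2\nu(\theta)/P^2+\beta\nu'(\theta)/P\qquad\text{satisfies}\qquad\int\omega\leq4\beta^2/P.
\]
Hoeffding's lemma gives $\E e^{-\Xi}\leq e^{\omega}$, and Jensen's inequality gives $\E e^{-\Xi/2}\geq1-\omega/2$. Hence $\E(e^{-\Xi/2}-1)^2\leq3\omega$ when $\omega\leq1$.

The vector $\sqrt{p^*_\theta}$ is the normalisation of $\sqrt{p_\theta}\,e^{-\Xi/2}$, and normalising at most doubles the distance to a unit vector. Therefore
\[
\E\big\|\sqrt{p_\theta^*}-\sqrt{p_\theta}\big\|^2\leq12\,\omega(\theta),
\]
and this is trivially true when $\omega>1$. By the Cauchy--Schwarz inequality, $\|\sqrt p-\sqrt{p^*}\|^2$ is jointly convex in $(p,p^*)$. It follows that
\[
\E\|z^*-z(x)\|^2\leq\E\|\psi^*-\psi\|_{L^2}^2\leq48\beta^2/P.
\]
So some rounding satisfies $\|z^*-z(x)\|\leq7\beta/\sqrt P$.

We have $p^*_\theta(y)\leq e^{2\beta n}(2D)^{-d(y,v_0)}$. Restricting $z^*$ to the ball of radius $5\beta n$ about $v_0$ thus changes it by at most $1/\sqrt P$ for large $n$. Let $\mathscr N$ be the set of data $(v_0,\dots,v_n,t_1^*,\dots,t_n^*)$ obtained in this way for which the restricted vector has norm at least $1/4$. Let $c_a$ be that vector, and $o_a=v_0$. Then (b) holds, and (a) follows from (\ref{eqenergy}). For given $v_0$ there are at most $(D+1)^n\binom{2n}n2^n$ data, which gives (c).

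\medskip\noindent\textbf{Step 4: Interpolation.}
Let $\lambda_x$ be the probability density on $\mathscr N\times\T$ proportional to $(2r-\|z(x)-\tau\cdot c_b\|)_+$, and put
\[
\zeta(x)=\sum_{b\in\mathscr N}\int_\T\lambda_x(b,\tau)\,\tau\cdot c_b\,d\tau.
\]
Locally in $x$ only finitely many $b$ occur. Indeed, the support of $c_b$ must meet any finite set on which $z(x)$ has norm greater than $2r$. So $\zeta$ is continuous, equivariant, and locally supported in a fixed finite set.

Choose $a$ as in (a). Since $\|\tau\cdot c_a-c_a\|\leq2\pi L|\tau|$, the normalising constant of $\lambda_x$ is at least $r^2/(4\pi L)$. Consequently
\begin{equation}\label{eqlambda}
\lambda_x\leq8\pi L/r,\qquad\|\tau\cdot c_b-c_a\|\leq3r\ \text{ whenever }\lambda_x(b,\tau)>0.
\end{equation}
In particular $\|\zeta(x)-c_a\|\leq3r$. Also $\|\zeta(x)\|\leq1$.

\medskip\noindent\textbf{Step 5: Random linear forms.}
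Let $\gamma_{y,l,j}$ be independent standard complex Gaussian variables, where $1\leq l\leq L$, $1\leq j\leq4M$, and $y$ runs over the union of the balls in (b). Put $G_{l,j}(v)=\sum_y\gamma_{y,l,j}v_l(y)$ and
\[
s_{l,j}(x,\gamma)=\big(4M\|\zeta_l(x)\|^2-j\big)_+\,G_{l,j}(\zeta(x)).
\]
These functions are $N$-invariant and have weight $l$. At most $4M$ of them are nonzero at any point. We must exclude common zeros.

For $a\in\mathscr N$ let $I_a=\{(l,j):1\leq j\leq M\|c_{a,l}\|^2\}$. Then
\[
3M/64\leq M/16-L\leq|I_a|\leq M.
\]
Consider the seminorm
\[
X_a(v)=\sum_{(l,j)\in I_a}|G_{l,j}(v)|/\|c_{a,l}\|.
\]
For fixed $v$ it is a sum of moduli of independent Gaussians whose variances add up to at most $M\|v\|^2$. A centred complex Gaussian $\xi$ of variance $\sigma^2$ satisfies $\E e^{|\xi|/r}\leq2e^{\sigma^2/2r^2}$, because $|\xi|/r\leq|\xi|^2/2\sigma^2+\sigma^2/2r^2$. So for $\|v\|\leq3r$ we have
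\[
\E e^{X_a(v)/r}\leq2^Me^{9M/2}\leq e^{2n}.
\]
Put
\[
\Theta_a=\sum_b\int_{\{\tau:\ \|\tau\cdot c_b-c_a\|\leq3r\}}\exp\big(X_a(\tau\cdot c_b-c_a)/r\big)\,d\tau.
\]
Only those $b$ for which the supports of $c_b$ and $c_a$ meet contribute. Hence $\E\Theta_a\leq e^{(Q+2)n}$ by (c).

Let $\kappa=320(2Q+4)r/\varepsilon$. Let $\mathscr B_a$ be the event that at least one of the following holds:
\begin{enumerate}
\item[(i)] $\Theta_a>e^{(2Q+3)n}$;
\item[(ii)] $|G_{l,j}(c_a)|<\kappa\|c_{a,l}\|$ for at least $M/64$ pairs $(l,j)\in I_a$;
\item[(iii)] $|\gamma_{y,l,j}|>e^n$ for some $l$, $j$ and some $y$ within $5\beta n$ of $o_a$.
\end{enumerate}
For large $n$, (i) and (iii) have probability at most $e^{-(Q+1)n}$. A standard complex Gaussian has modulus less than $\kappa$ with probability at most $\kappa^2$, so for $\kappa\leq1$ the probability of (ii) is at most $(2\kappa^{1/32})^M$. We now fix $P$ so large that
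\[
(2\kappa^{1/32})^{\varepsilon/5}\leq e^{-(Q+1)}.
\]
This is possible because $Q$ does not depend on $P$.

Thus $\mathscr B_a$ has probability at most $3e^{-(Q+1)n}$. It depends only on the variables within $15\beta n$ of $o_a$, so it shares variables with at most $e^{Qn}$ events $\mathscr B_b$. By the invariant local lemma (Lemma \ref{lemLLL}), the set $\Omega_0$ of configurations avoiding all the $\mathscr B_a$ carries an $N$-invariant probability measure. This set is compact, since the events are open and (iii) bounds the variables.

\medskip\noindent\textbf{Step 6: There is no common zero.}
Let $\gamma\in\Omega_0$ and $x\in\Lo'$, and suppose that all the $s_{l,j}(x,\gamma)$ vanish. Choose $a$ as in (a) and write $\zeta=\zeta(x)$. By convexity and (\ref{eqlambda}),
\[
\exp\big(X_a(\zeta-c_a)/r\big)\leq(8\pi L/r)\,\Theta_a.
\]
Since (i) fails, for large $n$ we get $X_a(\zeta-c_a)\leq(2Q+4)rn\leq\kappa M/64$.

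If $(l,j)\in I_a$ and $j\geq4M\|\zeta_l\|^2$, then $\|c_{a,l}\|\leq2\|c_{a,l}-\zeta_l\|$. There are at most $4M(3r)^2\leq M/64$ such pairs. For the other pairs of $I_a$, of which there are at least $M/32$, we have $G_{l,j}(\zeta)=0$. The sum of $|G_{l,j}(c_a)|/\|c_{a,l}\|$ over them is therefore at most $X_a(\zeta-c_a)\leq\kappa M/64$. So at least $M/64$ of its terms are less than $\kappa$. This is (ii), a contradiction.

Lemma \ref{lemsections} now gives $u^{4M}=0$ on $\Lo'/N$.
\end{proof}

\subsection{Loops which stay near an orbit}

From here to the end of the section, $\Gamma$ has a symmetric generating set with at most $D$ elements.

\begin{proposition}\label{proporbit}
Given $D$, $\varepsilon$ and $R$, there are $R'$ and $n_0$ such that $u^m=0$ on $|Z(n)\cap Y[R]|\setminus|Z[R']|$ whenever $n\geq n_0$ and $m\geq\varepsilon n$.
\end{proposition}

\begin{proof}
Put $J=D^{R+1}$, which bounds the size of a ball of radius $R$. Choose $\eta>0$ with $17\eta J^2<\varepsilon$, and put
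\[
\rho=\lceil2/\eta\rceil+2R,\qquad q_0=\lceil2\pi/\eta\rceil^{D^{\rho+1}},\qquad R'=q_0\rho+2R.
\]
Call $h\in\Gamma$ \emph{large} if $h^{\Z}\not\subset B_{q_0\rho}$. For large $h$ there is a nontrivial character $\chi$ of $h^{\Z}$, of finite order, with $|\chi-1|\leq\eta$ on the finite set $\Sigma=h^{\Z}\cap B_\rho$. This is clear if $h$ has infinite order. If its order is finite and exceeds $q_0$, the pigeonhole principle gives two distinct characters which are $\eta$-close on $\Sigma$, and we take their quotient. If its order is at most $q_0$, then $\Sigma$ generates a proper subgroup because $h$ is large, and we take $\chi$ trivial on it.

Fix such a $\chi$ for each large $h$. Write $\chi(h)=\e(\xi_h)$ with $0<\xi_h<1$, and let $q_h$ be the denominator of $\xi_h$. Choose a representative $b\in B_R$ of each $h^{\Z}$-orbit in $h^{\Z}B_R$, and put $f_h(h^jb)=\chi(h^j)$. If $d(v,v')\leq\lceil2/\eta\rceil$, then $f_h(v)/f_h(v')\in\chi(\Sigma)$. Since $|f_h|=1$, it follows that $f_h$ is $\eta$-Lipschitz.

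Let $x$ be a loop in our space, with monodromy $g$. It visits at most $J$ points $y$ of $T_g$. For such a point, with lift $\tilde y$, let $\mu_x(y)>0$ be the time spent there in one period, and put $h(y)=\tilde y^{-1}g\tilde y$. The loop $\tilde y^{-1}x$ lies in $h(y)^{\Z}B_R$. Its diameter exceeds $R'$, so $h=h(y)$ is large. The function
\[
\phi_y(t)=f_h(\tilde y^{-1}x(t))\,\e(-\xi_ht)
\]
is periodic, has modulus $1$, and has total variation at most $\eta n+2\pi$. By Lemma \ref{lemFourier} with $v=2(\eta n+2\pi)$, we have $\widehat{\phi_y}(l)\neq0$ for some $|l|\leq L:=\lceil4(\eta n+2\pi)\rceil$.

For $h$ large, $|l|\leq L$ and $1\leq j\leq J$, put
\[
s_{h,l,j}(x)=\sum_{y:\ h(y)=h}\Big(\mu_x(y)\,\widehat{\phi_y}(l)^{q_h}\Big)^j.
\]
Changing $\tilde y$ multiplies $\phi_y$ by a $q_h$-th root of unity, and left translation of $x$ changes nothing. So $s_{h,l,j}$ is well defined. It is continuous on each cyclic simplex, thanks to the factor $\mu_x(y)$. Its weight is $jq_h(\xi_h+l)\neq0$.

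By Newton's identities, the first $J$ power sums of at most $J$ numbers vanish only if all the numbers do. So these functions have no common zero. At most $J^2(2L+1)$ of them are nonzero at a point, and this is at most $\varepsilon n$ for large $n$. Apply Lemma \ref{lemsections} with $N$ trivial and $\Omega_0$ a point.
\end{proof}

\subsection{Proof of Theorem \ref{thmnil}}

We may assume $\varepsilon\leq1$. Take $R_1$ from Proposition \ref{propmoving} for $\varepsilon/3$. Then take $R_0$ from Proposition \ref{proporbit} for $\varepsilon/3$ and $R_1$. Let $R\geq R_0$ and $m_1=\lceil\varepsilon n/3\rceil$.

The space $|Z(n)|\setminus|Y[R_1]|$ is a disjoint union over the conjugacy classes of monodromies $g$. The group $N=\Gamma_g/g^{\Z}$ acts freely on the vertices of $T_g$. Projecting loops to $T_g$ maps the part indexed by $g$, continuously and equivariantly, to $\Lo/N$. So $u^{m_1}=0$ on $|Z(n)|\setminus|Y[R_1]|$.

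Put $X=Z(n)\cap(Y[R_1]\cup Z[R])$ and $X'=Z(n)\cap Z[R]$. By Lemma \ref{lemS} and the two propositions, $S^{m_1}$ vanishes on the cyclic homology of both ends of the exact sequence
\[
0\to C(X)/C(X')\to C(Z(n))/C(X')\to C(Z(n))/C(X)\to0.
\]
Hence $S^{2m_1}$ vanishes on that of the middle term. For large $n$ we have $2m_1\leq\varepsilon n$. \qed

\section{Comparison with the left hand side}

\subsection{Bounded loops and the classifying space}

We recall the definition of the assembly map \cite{DL,CT}. For a $\Gamma$-set $X$, let $\mathscr A(X)$ be the linear category with object set $X$ and $\mathrm{Hom}(q,p)=\bigoplus_{gq=p}Ag$. Consider a $\Gamma$-simplicial complex with an invariant ordering and finitely many orbits of simplices, and let $X_p$ be its set of $p$-simplices. Its homology with coefficients in $HP(A)$ is that of the total complex of $p\mapsto CP(\mathscr A(X_p))$. For a general complex one takes the direct limit over such subcomplexes. The assembly map is induced by the projection to a point, for which $\mathscr A=A\rtimes\Gamma$.

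\begin{proposition}\label{propRips}
There is an isomorphism, compatible with the maps to $HP_*(A\rtimes\Gamma)$,
\[
H_*^\Gamma(\EG;HP(A))\cong\varinjlim_FHP_*(C(Z[F])).
\]
\end{proposition}

\begin{proof}
The poset of nonempty finite subsets of $\Gamma$ is a model for $\EG$. Indeed, its stabilisers are finite, and the fixed poset of a finite subgroup is directed. It is the union of the subposets $\mathscr P_F=\{W:W^{-1}W\subset F\}$, each of which has finitely many orbits of chains.

Let $X_p$ be the set of chains $W_0\subsetneq\dots\subsetneq W_p$ in $\mathscr P_F$. Let $\mathscr A'_p\subset\mathscr A(X_p)$ be the full subcategory of the chains with $1\in W_0$. These subcategories are preserved by the face maps. Every orbit contains such a chain, so each inclusion is an equivalence of categories, and induces an isomorphism on $HP_*$ \cite{McC}.

The cyclic module of $\mathscr A_p'$ is a sum of copies of the spaces $C_\sigma$. There is one copy for each chain which is fixed by the monodromy $g$ of $\sigma$ and satisfies $1\in x_i^{-1}W_0$ for all $i$. These are the $p$-simplices of the poset
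\[
\{W\in\mathscr P_F:\ gW=W,\ V(\sigma)\subset W\}.
\]
This poset has least element $V(\sigma)$ if $\sigma\in Z[F]$, and is empty otherwise. So the cyclic modules of the $\mathscr A'_p$ form a finite resolution of $C(Z[F])$. Since $CP$ is exact, $H_*^\Gamma(\mathscr P_F;HP(A))\cong HP_*(C(Z[F]))$, naturally in $F$.
\end{proof}

\subsection{Proof of the isomorphism in Theorem \ref{thmiso}}

The complex $CP^{b}=\bigcup_FCP(C(Z[F]))$ is contained in $CP^{\lin}(A\rtimes\Gamma)$. By Proposition \ref{propRips}, we must show that the quotient is acyclic. Both complexes are directed unions over the finitely generated subgroups, so we may assume that $\Gamma$ is finitely generated.

Let $c$ be a homogeneous chain with $c_j\in C(Z(K(j+1)))$ and $\partial c\in CP^b$, where $K\geq1$ is an integer. Apply Theorem \ref{thmnil} with $\varepsilon=1/(100K)$, and choose $R\geq R_0$ such that $\partial c\in CP(C(Z[R]))$. Put $M=C(Z)/C(Z[R])$, and let $M^n\subset M$ be the image of $C(Z(n))$. Then $c$ is a cycle of $CP(M)$, and we look for a primitive of linear propagation.

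For all large $k$, and $n_0\leq n\leq12Kk$, the following holds.
\begin{itemize}
\item[$(*)$] If $z$ is homogeneous, and $z_j\in M^n$ and $(\partial z)_j=0$ for all $j\leq2k$, then there is $w\in CP(M^n)$ with $(z-\partial w)_j=0$ for all $j\leq k$.
\end{itemize}
Indeed, let $k'\in\{k,k+1\}$ have the parity of $z$, and let $m=\lceil\varepsilon n\rceil$. Then $k'+2m\leq2k$. The truncation of $z$ defines a class in $HC_{k'+2m}(M^n)$, whose image under $S^m$ in $HC_{k'}(M^n)$ is zero.

Let $k_i=2^ik_0$ with $k_0$ large. Applying $(*)$ to $c$ gives $w^{(i)}\in CP(M^{3Kk_i})$ such that $c-\partial w^{(i)}$ vanishes in degrees $\leq k_i$. For $i\geq1$, the difference $z^{(i)}=w^{(i+1)}-w^{(i)}$ lies in $CP(M^{12Kk_{i-1}})$, and $\partial z^{(i)}$ vanishes in degrees $\leq2k_{i-1}$. Applying $(*)$ again gives $v^{(i)}\in CP(M^{12Kk_{i-1}})$ such that $z^{(i)}-\partial v^{(i)}$ vanishes in degrees $\leq k_{i-1}$. The series
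\[
w=w^{(1)}+\sum_{i\geq1}\big(z^{(i)}-\partial v^{(i)}\big)
\]
is finite in each degree, and $\partial w=c$. In degree $j$ only the terms with $k_{i-1}<j$ contribute, so $w_j\in M^{3Kk_1+12Kj}$. Thus $w$ lifts to a chain of $CP^{\lin}$ whose boundary differs from $c$ by an element of $CP(C(Z[R]))$. \qed

\subsection{The linear bound is optimal}

The next statement completes the proof of Theorem \ref{thmiso}.

\begin{proposition}
Let $\Gamma=(\Z/2)\wr\Z$, and let $A=\C[\bigoplus_{\mathbb N}\Z]$ with the trivial action. If $f\geq0$ and $f(k)/k\to\infty$, there is a periodic cycle $c$ with $c_k\in C(Z(f(k)))$ for all $k$, whose class in $HP_0(A\rtimes\Gamma)$ is not in the image of the assembly map.
\end{proposition}

\begin{proof}
For $i\geq1$ let $g_i$ be the product of the lamps at $0$ and $i$. These involutions are pairwise non-conjugate. Choose even integers $k_1<k_2<\cdots$ with $f(k)\geq|g_i|(k+1)$ for $k>k_i$. By Burghelea's computation \cite{Bur}, a nonzero class in $H_{k_i+2}(\bigoplus_{\mathbb N}\Z;\C)$ gives a nonzero $a_i\in HP_0(A)$ with zero image in $HC_{k_i}(A)$.

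The algebra $A[g_i^{\Z}]$ is isomorphic to $A\times A$. Its class $a_i\otimes(1+g_i)/2$ has zero image in $HC_{k_i}$, so it is represented by a cycle $c^{(i)}$ which vanishes in degrees $\leq k_i$. The sum $c=\sum_ic^{(i)}$ is finite in each degree and satisfies the required bound.

The trace on $\C\Gamma$ which sums the coefficients over the conjugacy class of $g_i$ induces a map $HP_0(A\rtimes\Gamma)\to HP_0(A)$. It sends $c$ to $a_i/2\neq0$. So $c$ has nonzero components at infinitely many conjugacy classes, whereas a cycle of $C(Z[F])$ involves only finitely many.
\end{proof}

\section{The Chern--Baum--Connes assembly map and the pairing formula}

\subsection{Proof of Theorem \ref{thmCBC}}

For $A=\C$ one has $H_*^\Gamma(\EG;HP(\C))\cong H_*(\Gamma,F\Gamma)$, and the assembly map is the injection $B$ \cite[\S2.2]{CT}. By Theorem \ref{thmiso}, $HP_*^{\lin}(\C\Gamma)$ therefore injects in $HP_*(\C\Gamma)$, with image $B(H_*(\Gamma,F\Gamma))$. What remains is a count of dimensions.

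\begin{lemma}
The first map in (\ref{eqCBC}) is an isomorphism after tensoring with $\C$.
\end{lemma}

\begin{proof}
We take both parities together. The letter $M$ denotes a proper cocompact $spin^c$ $\Gamma$-manifold. For a proper $\Gamma$-complex $X$ put $\mathscr H(X)=\bigoplus_{\langle g\rangle}H_*(X^g/\Gamma_g;\C)$, so that $\mathscr H(\EG)=H_*(\Gamma,F\Gamma)$. We use the following known facts.
\begin{enumerate}
\item Poincar\'e duality identifies $K^*_{top}(\Gamma)$ with $K_*^\Gamma(\EG)=\varinjlim_MK_*^\Gamma(M)$ \cite[\S5]{CWW}.
\item There is a natural isomorphism $K_*^\Gamma(X)\otimes\C\cong\mathscr H(X)$ \cite[Theorem 7.3]{BCH}.
\item On $K^*_\Gamma(M)\otimes\C$ the map in question is the isomorphism $x\mapsto ch_M^\Gamma(x)\wedge Td_M^\Gamma$ onto delocalised cohomology, followed by integration over the fixed point manifolds. Under Poincar\'e duality, this integration is the transpose of the pullbacks $\pi_g^*$ from $H^*(\Gamma_g;\C)$ \cite[\S\S3, 4, 6]{CWW}.
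\end{enumerate}
Let $I_M$ be the image of $K_\Gamma^*(M)\otimes\C$ in $K^*_{top}(\Gamma)\otimes\C$, and let $J_M$ be the image of $\mathscr H(M)$ in $\mathscr H(\EG)$. By the first two facts, $I_M$ and $J_M$ have the same finite dimension, and these subspaces exhaust the respective groups. By the third, our map sends $I_M$ onto $J_M$. So it is bijective.
\end{proof}

\subsection{Proof of Theorem \ref{thmK}}

For the first statement, Theorem \ref{thmiso} reduces us to showing that Chern characters have linear propagation. Put $\mathcal A=A\rtimes\Gamma$.

An idempotent $p\in M_r(\mathcal A)$ defines a unital homomorphism $\C^2\to M_r(\mathcal A)$. Its Chern character is the image of a periodic cycle of $\C^2$ under this homomorphism and the matrix trace. It is thus a sum of tensors whose factors are entries of $1$ or $p$.

For $n\geq1$, the Chern character is obtained from the Hurewicz map $K_n(\mathcal A)\to H_n(GL(\mathcal A))$ and the maps
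\[
H_n(GL_r(\mathcal A))\longrightarrow HP_n(\C[GL_r(\mathcal A)])\longrightarrow HP_n(M_r(\mathcal A))\longrightarrow HP_n(\mathcal A);
\]
see \cite{Go} and \cite[\S\S8.4, 11.4]{Lo}. The first of these is induced by a chain map constructed by acyclic models. It sends a homogeneous simplex $(h_0,\dots,h_n)$ to a periodic chain whose tensor factors are among the $h_i^{-1}h_j$. A homology class involves only finitely many simplices.

In both cases all tensor factors, in all degrees, are scalar multiples of the entries of finitely many matrices over $\mathcal A$. These entries are supported in one finite subset of $\Gamma$, so the cycle has linear propagation.

We turn to the second statement. A class $\xi\in K_n(\mathcal S[\Gamma])$ comes from $\mathcal L^p[\Gamma]$ for some $p\geq1$. Apply the first statement to the unitalisation of $\mathcal L^p$, and split off the summand belonging to $\C\Gamma$. This shows that $ch(\xi)\in HP_n(\mathcal L^p[\Gamma])$ is in the image of the assembly map with coefficients in $\mathcal L^p$. For the transport groupoids $\mathscr G$ of the orbits of $\Gamma$ there are natural maps
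\[
HP(\mathcal L^p[\mathscr G])\longleftarrow HP(\mathcal L^1[\mathscr G])\stackrel{Tr}{\longrightarrow}HP(\C[\mathscr G]).
\]
The first is an equivalence, by excision \cite{CQ} and because $\mathcal L^p/\mathcal L^1$ is nilpotent. The second is constructed in \cite[\S3]{CT}. Both commute with assembly by naturality. Hence $ch^{\mathcal S}(\xi)\in B(H_n(\Gamma,F\Gamma))$.

Conversely, by \cite[\S\S3, 4]{CT}, the traced Chern character induces an isomorphism
\[
H_n^\Gamma(\EG;K(\mathcal S))\otimes\C\cong H_n^\Gamma(\EG;HP(\C)),
\]
compatible with assembly. So the image of $ch^{\mathcal S}$ spans $B(H_n(\Gamma,F\Gamma))$.

The existence and uniqueness of $\sum_i\lambda_i[M_i,x_i]$ now follow from Theorem \ref{thmCBC}. The first line of (\ref{eqindex}) is the pairing formula of \cite{CWW} for this class. The second holds because the image of $B$ has no component at elements of infinite order. \qed

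\medskip
We end with three remarks on the scope of these results.
\begin{enumerate}
\item The proof is uniform in the group. If the entries of an idempotent are supported in $\{1\}\cup\Sigma$, with $\Sigma$ symmetric and $|\Sigma|\leq D$, then its Chern character is represented in $C(Z[R])$ for the word metric of $\Sigma$. The radius $R$ depends only on $D$, and not on $\Gamma$, $A$ or the size of the matrix.
\item Theorem \ref{thmK} does not say that the Chern character is injective, nor that the $\lambda_i$ are rational. In particular we do not prove the isomorphism conjecture for $K_*(\mathcal S[\Gamma])$.
\item Entire cycles of $\C\Gamma$, for the fine bornology, have linear propagation. So their classes in $HP_*(\C\Gamma)$ are geometric. We do not know whether Theorem \ref{thmCBC} holds with entire cyclic homology in place of $HP^{\lin}_*$. That would require norm bounds on the primitives in Theorem \ref{thmnil}, which our proof does not provide.
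\end{enumerate}

\appendix
\section{The invariant local lemma}

The following statement is a form of the measurable local lemma; see \cite{Be}. The proof is the one of Moser and Tardos \cite{MT}, and we include it for completeness.

\begin{lemma}\label{lemLLL}
Let a countable group $N$ act on countable sets $Y$ and $\mathscr N$. Attach independent identically distributed random vectors to the points of $Y$. Let $(\mathscr B_a,Y_a)_{a\in\mathscr N}$ be an equivariant family, where $Y_a\subset Y$ is finite and nonempty and $\mathscr B_a$ is a Borel event depending only on the vectors in $Y_a$. Suppose that each $\mathscr B_a$ has probability at most $p$, that each $Y_a$ meets $Y_b$ for at most $\Delta$ indices $b$, and that $ep\Delta<1$. Then some $N$-invariant probability measure on configurations gives measure zero to every $\mathscr B_a$.
\end{lemma}

\begin{proof}
Call $a$ and $b$ neighbours if $Y_a\cap Y_b\neq\emptyset$. Give each point of $Y$ an infinite list of independent samples, and start with the first ones. In each round $t=1,2,\dots$, give the indices fresh independent uniform labels. Select $a$ if $\mathscr B_a$ currently holds and $a$ has the largest label among its neighbours $b$ for which $\mathscr B_b$ holds. On the selected sets $Y_a$, which are disjoint, pass to the next samples.

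Fix a selection $(a,t)$. Consider the finitely many selections from which $(a,t)$ can be reached by a chain of neighbouring selections with increasing times. The \emph{depth} of such a selection is the maximal length of such a chain. Of two neighbouring ones, the earlier is deeper. Join each of them, except $(a,t)$, to a neighbour of depth one less.

This gives a tree with root $a$, in which the children of a vertex are distinct neighbours of it. There are at most $(e\Delta)^k$ such trees with $k$ vertices. The tree determines which samples were tested at a vertex $b$: at $y\in Y_b$, the number of samples already discarded is the number of deeper vertices whose set contains $y$. Different vertices test different samples. So a given tree occurs with probability at most $p^k$.

Different selections of $a$ give trees with different numbers of vertices labelled $a$. The expected number of selections of $a$ is therefore at most $\sum_k(ep\Delta)^k<\infty$, and the configuration almost surely stabilises at every point. If $\mathscr B_a$ held in the limit, it would hold in all late rounds. In each of them $a$ would be selected with conditional probability at least $1/\Delta$, hence infinitely often. So the limit almost surely avoids every $\mathscr B_a$. Its law is invariant because the procedure is equivariant.
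\end{proof}

\begin{thebibliography}{99}
\bibitem{BC} P. Baum, A. Connes, Chern character for discrete groups, in \emph{A f\^ete of topology}, Academic Press, 1988.
\bibitem{BCH} P. Baum, A. Connes, N. Higson, Classifying space for proper actions and $K$-theory of group $C^*$-algebras, \emph{Contemp. Math.} 167 (1994).
\bibitem{Be} A. Bernshteyn, Measurable versions of the Lov\'asz local lemma, \emph{Adv. Math.} 353 (2019).
\bibitem{BS} S. Braun, R. Sauer, Volume and macroscopic scalar curvature, \emph{Geom. Funct. Anal.} 31 (2021).
\bibitem{Bur} D. Burghelea, The cyclic homology of the group rings, \emph{Comment. Math. Helv.} 60 (1985).
\bibitem{CWW} P. Carrillo Rouse, B.-L. Wang, H. Wang, Topological $K$-theory for discrete groups and index theory, arXiv:2012.12359.
\bibitem{Co} A. Connes, Cohomologie cyclique et foncteurs $\mathrm{Ext}^n$, \emph{C. R. Acad. Sci. Paris} 296 (1983).
\bibitem{CT} G. Corti\~nas, G. Tartaglia, Operator ideals and assembly maps in $K$-theory, \emph{Proc. Amer. Math. Soc.} 142 (2014); arXiv:1202.4999.
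\bibitem{CQ} J. Cuntz, D. Quillen, Excision in bivariant periodic cyclic cohomology, \emph{Invent. Math.} 127 (1997).
\bibitem{DL} J. Davis, W. L\"uck, Spaces over a category and assembly maps in isomorphism conjectures in $K$- and $L$-theory, \emph{$K$-Theory} 15 (1998).
\bibitem{Dr} V. Drinfeld, On the notion of geometric realization, \emph{Moscow Math. J.} 4 (2004).
\bibitem{Eck} B. Eckmann, Cyclic homology of groups and the Bass conjecture, \emph{Comment. Math. Helv.} 61 (1986).
\bibitem{EM} A. Engel, M. Marcinkowski, Burghelea conjecture and asymptotic dimension of groups, arXiv:1610.10076.
\bibitem{FR} E. Fadell, P. Rabinowitz, Generalized cohomological index theories for Lie group actions with an application to bifurcation questions for Hamiltonian systems, \emph{Invent. Math.} 45 (1978).
\bibitem{Go} T. Goodwillie, Relative algebraic $K$-theory and cyclic homology, \emph{Ann. of Math.} 124 (1986).
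\bibitem{Gr} M. Gromov, Volume and bounded cohomology, \emph{Publ. Math. IH\'ES} 56 (1982).
\bibitem{HLS} N. Higson, V. Lafforgue, G. Skandalis, Counterexamples to the Baum--Connes conjecture, \emph{Geom. Funct. Anal.} 12 (2002).
\bibitem{JOR} R. Ji, C. Ogle, B. Ramsey, Relatively hyperbolic groups, rapid decay algebras and a generalization of the Bass conjecture, arXiv:0707.3658.
\bibitem{LW} E. Lindenstrauss, B. Weiss, Mean topological dimension, \emph{Israel J. Math.} 115 (2000).
\bibitem{Lo} J.-L. Loday, \emph{Cyclic homology}, 2nd ed., Springer, 1998.
\bibitem{McC} R. McCarthy, The cyclic homology of an exact category, \emph{J. Pure Appl. Algebra} 93 (1994).
\bibitem{MT} R. Moser, G. Tardos, A constructive proof of the general Lov\'asz local lemma, \emph{J. ACM} 57 (2010).
\bibitem{OA1} OpenAI, The Bass trace conjecture and the characteristic-zero Kaplansky idempotent conjecture, preprint, September 2026, github.com/openai/math.
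\bibitem{OA2} OpenAI, The $\ell^1$-Bass conjecture for discrete groups, preprint, October 2026, github.com/openai/math.
\bibitem{OA3} OpenAI, An irrational-trace counterexample to reduced Baum--Connes, preprint, September 2026, github.com/openai/math.
\bibitem{PPST} P. Piazza, H. Posthuma, Y. Song, X. Tang, Higher Lefschetz formulas on $\Gamma$-proper manifolds, arXiv:2512.14318.
\bibitem{Pi} G. Pisier, Remarques sur un r\'esultat non publi\'e de B. Maurey, \emph{S\'eminaire d'analyse fonctionnelle} 1980--1981, \'Ecole Polytechnique.
\bibitem{Pu} M. Puschnigg, Local cyclic homology of group Banach algebras I: Hyperbolic groups, arXiv:1612.07588.
\bibitem{Yu} G. Yu, The Novikov conjecture for algebraic $K$-theory of the group algebra over the ring of Schatten class operators, \emph{Adv. Math.} 307 (2017).
\end{thebibliography}

\end{document}
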